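\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}

\newcommand{\W}{\mathcal{W}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\db}{\overline{\partial}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{The second variation of Perelman's $\mathcal{W}$-functional and the sharp stability of K\"ahler-Ricci solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the total second variation of Perelman's $\W$-functional at an arbitrary K\"ahler metric in an arbitrary direction. This extends and simplifies Pali's formula for variations of K\"ahler structures. We then prove the conjecture of Tian, Zhang and Zhu that the sign of the second variation at a K\"ahler-Ricci soliton decides the behaviour of the K\"ahler-Ricci flow on every nearby complex structure. We also show that the entropy satisfies a gradient inequality with the optimal exponent $3/4$ along K\"ahler structures. This gives the exact order of convergence of every K\"ahler-Ricci flow on a Fano manifold whose limit is smooth and which does not converge exponentially.
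\end{abstract}

\section{Introduction}

The second variation of Perelman's entropy \cite{Per} at a shrinking soliton was computed by Cao-Hamilton-Ilmanen \cite{CHI}, Cao-Zhu \cite{CZ} and Tian-Zhu \cite{TZ}. Pali \cite{Pa1} found a formula at arbitrary K\"ahler points, valid along variations of K\"ahler structures, and expected it to lead to sharp stability results. The effect of a deformation of the complex structure at a soliton was then studied by Hall-Murphy \cite{HM}, Pali \cite{Pa2} and Tian-Zhang-Zhu \cite{TZZ}. The last authors stated the sharp stability result as a conjecture. In this paper we remove the restriction on the direction in Pali's formula, we prove the conjecture, and we determine the rate of convergence.

Let $X$ be a compact connected oriented manifold of dimension $2n$ and set
\[
\W(g,f):=\int_X\big(|\nabla f|^2+\Scal_g+2f-2n\big)e^{-f}dV_g .
\]
For a volume form $\Omega>0$ let $f:=\log(dV_g/\Omega)$ and
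\[
\W_\Omega(g):=\W(g,f),\quad \Ric_g(\Omega):=\Ric_g+\nabla df,\quad \dv_\Omega:=e^f\dv(e^{-f}\,\cdot\,).
\]
As in \cite{Pa1}, $\nabla_GD\W_\Omega$ is the Hessian for the metric $G=\int_X\langle\cdot,\cdot\rangle_g\Omega$ on the space of Riemannian metrics. We identify $2$-tensors with endomorphisms by means of $g$, and all pointwise norms are tensor norms. On a K\"ahler manifold, $\partial^g+\db$ is the covariant exterior derivative of $T_X$-valued forms.

\begin{theorem}\label{formula}
Let $(X,J,g)$ be a compact K\"ahler manifold, let $\Omega=e^{-f}dV_g$ be any volume form and let $\xi:=J\nabla f$. Let $v$ be any symmetric $2$-tensor, with $J$-linear part $B$ and $J$-anti-linear part $A$. Then
\begin{align*}
\nabla_GD\W_\Omega(g)(v,v)={}&\int_X\Big\{\Tr\big[B^2\Ric_g(\Omega)\big]+2\langle\dv_\Omega A,\dv_\Omega B\rangle\Big\}\Omega\\
&+\frac12\int_X\Big\{\langle JL_\xi A,A\rangle-|\db A|^2-|\partial^gB|^2\Big\}\Omega .
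\end{align*}
\end{theorem}

The variations in the main theorem of \cite{Pa1} satisfy $\db A=0$ and $\partial^gB=0$. For them no term quadratic in $\nabla A$ survives.

A \emph{Fano structure} is a K\"ahler structure $(J,\omega)$ with $\omega=g(J\cdot,\cdot)\in2\pi c_1(X,J)$. Its Ricci potential $h$ and the tensor $S$ are defined by
\[
\Ric(\omega)+i\partial\db h=\omega,\qquad\int_Xe^{-h}dV_g=1,\qquad S:=\Ric_g+\nabla dh-g .
\]
Thus $S$ is the anti-linear part of $\nabla dh$, and the structure is a K\"ahler-Ricci soliton when $S=0$. Pulling back the K\"ahler-Ricci flow $\dot\omega=\omega-\Ric(\omega)$ by the flow of $-\frac12\nabla h$, we obtain a family of Fano structures with fixed $\omega$ and
\begin{equation}\label{flow}
\dot g=-S,\qquad \dot J=-\tfrac12L_{\nabla h}J .
\end{equation}
We call it simply \emph{the flow}. The entropy $\mu(g):=\inf\{\W(g,f):\int_X e^{-f}dV_g=1\}$ is non-decreasing along it.

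Let $(J_0,g_0)$ be a K\"ahler-Ricci soliton with Ricci potential $f$ and entropy $\mu_0$, and let $\Omega=e^{-f}dV_{g_0}$. The space $\cH$ of symmetric anti-linear $A$ with $\db A=0$ and $\dv_\Omega A=0$ represents $H^1(X,T_X)$. A ball in $\cH$ parametrizes the Kuranishi family $X_\tau=(X,J_\tau)$. By Theorem \ref{formula} the second variation on $\cH$ is given by the self-adjoint operator
\[
N:=\tfrac12J_0L_\xi .
\]
For this special case see also \cite{HM,Pa2,TZZ}, and for related Weitzenb\"ock formulas on solitons see \cite{Pa2,NO,LT}. We split $\cH=\cH^+\oplus\cH^0\oplus\cH^-$ and $\tau=\tau^++\tau^0+\tau^-$ according to the sign of the eigenvalues of $N$.

\begin{theorem}[Main result]\label{main}
Let $(X,J_0,g_0)$ be a compact K\"ahler-Ricci soliton. There exist $\varepsilon,\delta>0$ with the following property. Let $|\tau|<\varepsilon$ and let $g(t)$ be the flow starting from any K\"ahler metric in $2\pi c_1(X_\tau)$.
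\begin{enumerate}
\item[(a)] If $\tau^+=0$, then the flow converges in $C^\infty$, at rate $O(t^{-1/2})$, to a K\"ahler-Ricci soliton of entropy $\mu_0$.
\item[(b)] If $\tau^+\neq0$, then $\lim_{t\to\infty}\mu(g(t))\geq\mu_0+\delta$.
\end{enumerate}
\end{theorem}

This proves the conjecture stated in the introduction of \cite{TZZ}, with an explicit rate in (a) and a uniform gap in (b). The conjecture calls the limit in case (b) a singular soliton. This has to be read as ``possibly singular'', since $X_\tau$ is homogeneous in the example of \cite{PP}. The K\"ahler-Einstein case, with an unspecified polynomial rate, is due to Tian-Zhu and Sun-Wang (see \cite{SW}). In \cite{TZZ} convergence is proved for $\tau\in\cH^0$. It is also proved there when $\cH^+=0$ and every $X_\sigma$ with $\sigma\in\cH^0$ carries a soliton.

The rate comes from the next inequality. For $g$ near $g_0$ the infimum $\mu(g)$ is attained by a unique function $f_g$, which depends smoothly on $g$ \cite{SW}. The gradient of $\mu$ is $-Z$, where $Z:=\Ric_g+\nabla df_g-g$.

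\begin{theorem}\label{loj}
All Fano structures in a $C^\infty$-neighbourhood of a compact K\"ahler-Ricci soliton satisfy
\[
|\mu(g)-\mu_0|^{3/4}\leq C\,\|Z\|_{L^2}.
\]
At the K\"ahler-Einstein metric of the Mukai-Umemura threefold the exponent $3/4$ cannot be lowered.
\end{theorem}

The inequalities of \cite{SW,TZZ} rest on analyticity and do not give the exponent. Ours is modelled on Neeman's inequality for moment maps \cite{Ne}.

By \cite{CSW,HL}, the flow on a Fano manifold $Y$ determines two canonical degenerations: one from $Y$ to a variety $W(Y)$, and one from $W(Y)$ to the limit $Y_\infty$. In case (a) above we will see that $W(X_\tau)\cong X_{\tau^0}$.

\begin{theorem}\label{rate}
Let $Y$ be a Fano manifold such that $Y_\infty$ is smooth. Then every flow $g(t)$ on $Y$ converges in $C^\infty$ to a soliton $g_\infty$, at rate $O(t^{-1/2})$. If $W(Y)\cong Y_\infty$, the convergence is exponential. Otherwise there is $\gamma>0$ such that
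\[
\mu(g_\infty)-\mu(g(t))\sim\frac{\gamma}{t^2},\qquad
\int_X|g(t)-g_\infty|^2_{g_\infty}e^{-h_\infty}dV_{g_\infty}\sim\frac{8\gamma}{t}.
\]
\end{theorem}

When $Y_\infty$ is a smooth K\"ahler-Einstein manifold, Lam \cite{La} has recently described the K\"ahler potentials of the flow up to bounded Mabuchi distance. Theorem \ref{rate} allows any smooth soliton as limit, but it does not recover Lam's iterated logarithms. We do not prove that $\gamma$ is independent of the initial metric, and we do not obtain rates for singular limits.

\section{The total second variation of $\W$ at a K\"ahler point}

This section contains the proof of Theorem \ref{formula}.

\begin{proof}
Expanding the symmetrized derivative in the Riemannian formula \cite[Theorem 1]{Pa1} gives, in a real orthonormal frame,
\[
\nabla_GD\W_\Omega(v,v)=\int_X\big\{\Tr[v^2\Ric_g(\Omega)]+I\big\}\Omega,\qquad
I:=\nabla_\alpha v_{\beta\gamma}\nabla_\beta v_{\alpha\gamma}-\tfrac12|\nabla v|^2 .
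\]
In a unitary frame set $a_{jkl}=\nabla_jA_{\bar k\bar l}$, $b_{jkl}=\nabla_{\bar k}B_{j\bar l}$ and $c_{jkl}=\nabla_{\bar j}A_{\bar k\bar l}$. Write $|a|^2=\sum|a_{jkl}|^2$, and similarly for $b$ and $c$. Sorting the components of $\nabla v$ by type, we find $\frac12|\nabla v|^2=|a|^2+2|b|^2+|c|^2$ and
\[
\nabla_\alpha v_{\beta\gamma}\nabla_\beta v_{\alpha\gamma}
=2c_{jkl}\overline{c_{kjl}}+4\operatorname{Re}\big(a_{jkl}\overline{b_{jkl}}\big)+2b_{jkl}\overline{b_{jlk}} .
\]
Moreover $|\db A|^2=2\sum|c_{jkl}-c_{kjl}|^2$ and $|\partial^gB|^2=2\sum|b_{jkl}-b_{jlk}|^2$. Hence
\begin{equation}\label{ptw}
I=|c|^2-|a|^2+4\operatorname{Re}\big(a_{jkl}\overline{b_{jkl}}\big)-\tfrac12|\db A|^2-\tfrac12|\partial^gB|^2 .
\end{equation}

Let $\nabla^f_j:=\nabla_j-f_j$. The curvature has type $(1,1)$, so $\nabla_j^f\nabla_k=\nabla_k\nabla_j^f+f_{jk}$. Two integrations by parts give
\[
\int_X\nabla_jA_{\bar k\bar l}\,\nabla_kB_{\bar jl}\;\Omega
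=\int_X\big(\nabla_k^fA_{\bar k\bar l}\,\nabla_j^fB_{\bar jl}-f_{jk}A_{\bar k\bar l}B_{\bar jl}\big)\Omega .
\]
The $f_{jk}$ are the components of the anti-linear part of $\Ric_g(\Omega)$. Therefore
\begin{equation}\label{mixed}
\int_X\Big\{4\operatorname{Re}\big(a_{jkl}\overline{b_{jkl}}\big)+2\Tr[AB\Ric_g(\Omega)]\Big\}\Omega
=2\int_X\langle\dv_\Omega A,\dv_\Omega B\rangle\Omega .
\end{equation}

Next we use $[\nabla_j,\nabla_{\bar j}]A_{\bar k\bar l}=R_{p\bar k}A_{\bar p\bar l}+R_{p\bar l}A_{\bar k\bar p}$ and $i\nabla_\xi=f_j\nabla_{\bar j}-f_{\bar j}\nabla_j$. Integration by parts yields
\[
\int_X(|c|^2-|a|^2)\Omega=\int_X\big(i\nabla_\xi A_{\bar k\bar l}-2R_{p\bar k}A_{\bar p\bar l}\big)\overline{A_{\bar k\bar l}}\;\Omega .
\]
On the other hand
\begin{align*}
\Tr[A^2\Ric_g(\Omega)]&=2(R_{p\bar k}+f_{p\bar k})A_{\bar p\bar l}\overline{A_{\bar k\bar l}},\\
i(L_\xi A)_{\bar k\bar l}&=i\nabla_\xi A_{\bar k\bar l}+f_{p\bar k}A_{\bar p\bar l}+f_{p\bar l}A_{\bar k\bar p}.
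\end{align*}
Composition with $J$ multiplies the $(0,2)$-components by $i$. We obtain
\begin{equation}\label{pure}
\int_X\big\{|c|^2-|a|^2+\Tr[A^2\Ric_g(\Omega)]\big\}\Omega=\frac12\int_X\langle JL_\xi A,A\rangle\Omega .
\end{equation}
The theorem follows from (\ref{ptw}), (\ref{mixed}) and (\ref{pure}).
\end{proof}

\section{Properties of the deformations of a soliton}

From now on $(J_0,g_0,\omega)$ is a soliton, and $f,\Omega,\xi$ refer to it. We have $f_{g_0}=f$. The norm $\|\cdot\|$, the norm on $\cH$ and orthogonality are those of $L^2(g_0,\Omega)$. One prime and two primes on a tensor denote its linear and anti-linear parts. For any K\"ahler structure and any real function $u$,
\begin{equation}\label{ham}
(\nabla du)''=-\tfrac12JL_{J\nabla u}\,g .
\end{equation}

\textbf{The operators.} Set $\Delta_f:=\Delta-\nabla_{\nabla f}$ and, on functions,
\[
\Box:=-\tfrac12\Delta_f,\qquad\Box':=\Box-\tfrac i2\xi,\qquad\Box'':=\Box+\tfrac i2\xi .
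\]
These operators are self-adjoint and commute. Futaki's identity \cite{Fu}
\[
\int_X\sum|\nabla_{\bar k}\nabla_{\bar l}u|^2\,\Omega=\int_X\bar u\;\Box''(\Box''-1)u\;\Omega
\]
shows that $\Box',\Box''\geq1$ on functions of mean zero. It also shows that $\ker(\Box''-1)$ is the space of holomorphy potentials of mean zero.

Let $K$ be the identity component of the group of holomorphic isometries. Each $\zeta$ in its Lie algebra $\fk$ equals $J_0\nabla u_\zeta$ with $\int_Xu_\zeta\Omega=0$, and the $u_\zeta$ form the real kernel of $\Box-1$. We put $|\zeta|:=\|u_\zeta\|$. The field $\xi$ is central in $\fk$. Let $\cN$ be the space of real parts of holomorphy potentials, constants included. Its $\xi$-invariant elements are the functions $u_\zeta+\mathrm{const}$.

On symmetric $2$-tensors set $\cL v:=\frac12\Delta_fv+\Rm(v)$, where $\Rm(g_0)=\Ric_{g_0}$. This operator is self-adjoint and preserves types. We use two standard identities (see \cite{CZ2}). First, $\cL\nabla du=\nabla d(1-\Box)u$. Second, the derivative of $\Ric_g(\Omega)-g$ at $g_0$ in a direction $v$ with $\dv_\Omega v=0$ is $-\cL v$.

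\textbf{The coordinates.} We use Kuranishi's construction \cite{Ku} with the weighted adjoint of $\db$, as in \cite[Sections 1 and 2]{TZZ}. It is unobstructed. The $J_\tau$ are compatible with $\omega$, and we scale the parameter so that $g_\tau=g_0+\tau+O(|\tau|^2)$. The family is complete at each point near $0$. It is also $K$-equivariant and holomorphic, so that
\begin{equation}\label{equiv}
L_\zeta J_\tau=dJ_\tau(L_\zeta\tau)\quad(\zeta\in\fk),\qquad dJ_\tau(J_0\sigma)=J_\tau\,dJ_\tau(\sigma)\quad(\sigma\in\cH).
\end{equation}
A small pair $x=(\tau,\chi)$, with $\chi$ a real function, defines the Fano structure
\[
(J_\tau,\ \omega_x:=\omega+i\partial_\tau\db_\tau\chi=\omega+d\alpha_x),\qquad\alpha_x:=-\tfrac12d\chi\circ J_\tau .
\]
Its Ricci potential is
\begin{equation}\label{ricpot}
h(x)=h(\tau,0)+\chi+\log(\omega_x^n/\omega^n)+\mathrm{const}.
\end{equation}
We set $u_\zeta(x):=u_\zeta+\alpha_x(\zeta)$ and $\theta(x):=f+\alpha_x(\xi)$. Cartan's formula gives
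\begin{equation}\label{cartan}
\omega_x(\zeta,\cdot)=-du_\zeta(x)+L_\zeta\alpha_x .
\end{equation}
We write $\|x\|:=|\tau|+\|\chi\|_{H^4}$.

\begin{lemma}\label{gauge}
There is an integer $k_0$ with the following property. Let $(J,g)$ be a Fano structure at small $C^{k_0}$-distance $d$ from the soliton. Then its pull-back by some diffeomorphism $\Phi$ is given by a pair $(\tau,\chi)$ with $\chi\perp\cN$ and
\[
|\tau|+\|\chi\|_{C^4}+\operatorname{dist}_{C^2}(\Phi,\mathrm{id})\leq Cd .
\]
Moreover $\tau$ differs by $O(d^2)$ from the projection of $g-g_0$ to $\cH$.
\end{lemma}

\begin{proof}
Kuranishi's proof of completeness produces $\Phi$ and $\tau$ with $\Phi^*J=J_\tau$ by the implicit function theorem. The pulled-back K\"ahler form is cohomologous to $\omega$, and its potential $\chi$ of mean zero is found by solving a Poisson equation. For $k_0$ large, $(\Phi,\tau,\chi)$ is a $C^1$ function of the data in the stated norms.

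Apply this construction to $(a^*J,a^*g)$, with $a\in\operatorname{Aut}(X,J_0)$ near the identity. At the soliton, the derivative of $\chi$ with respect to $a$ maps onto the elements of $\cN$ of mean zero. So the implicit function theorem gives $a=\mathrm{id}+O(d)$ with $\chi\perp\cN$.

Finally, $\Phi^*g-g$ is a Lie derivative of $g_0$ up to $O(d^2)$, and $\Phi^*g-g_0=\tau+(\nabla d\chi)'+O(d^2)$. Lie derivatives of $g_0$ and $J_0$-linear tensors are orthogonal to $\cH$.
\end{proof}

\begin{lemma}\label{lin}
We have $h(\tau,0)=f+O(|\tau|^2)$, and $\cL=N$ on $\cH$. Let $dS$ be the derivative of $S(x)$ at $0$. Then $dS(\tau,0)=-N\tau$. If $y=(\tau,\chi)$ satisfies $\tau^0=0$ and $\chi\perp\cN$, then
\[
\|y\|\leq C\|dS(y)\|,\qquad dS(y)\perp\ker\cL .
\]
\end{lemma}

\begin{proof}
The volume form of $g_\tau$ does not depend on $\tau$, and $J_\tau\nabla_{g_\tau}f=\xi$. By (\ref{ham}),
\[
\Ric_{g_\tau}(\Omega)-g_\tau=\big(\nabla d(f-h)\big)'-\tfrac12J_\tau L_\xi g_\tau .
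\]
The derivative of the left side at $0$ is $-\cL\tau$, which is anti-linear. Hence $\cL\tau=N\tau$, and the derivative of $h$ is constant. It is zero by the normalization of $h$. Then (\ref{ham}) gives $dS(\tau,0)=-N\tau$.

For $\tau=0$ the function $f+f_{\bar j}\chi_j$ is a holomorphy potential for $\omega_x$, so we may subtract it from $h$ when computing $S_{\bar k\bar l}$. By (\ref{ricpot}),
\[
dS(0,\chi)_{\bar k\bar l}=\nabla_{\bar k}\nabla_{\bar l}(1-\Box')\chi .
\]
This operator has order four and injective symbol. On functions of mean zero its kernel is that of $(\Box''-1)(\Box'-1)$, so its real kernel is $\cN$. Its image is orthogonal to $\cH$, whose elements are divergence free. The estimate follows.

Finally $(1-\Box')\chi\perp\ker(\Box-1)$, so $(1-\Box')\chi=(1-\Box)u$ for some $u$. Thus $dS(0,\chi)$ lies in the image of $\cL$, as does $N\tau$.
\end{proof}

For a Fano structure put $\cE:=\W(g,h)=2\int_Xhe^{-h}dV_g$.

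\begin{lemma}\label{compare}
Fano structures near the soliton satisfy
\[
C^{-1}\|S\|\leq\|Z\|\leq C\|S\|,\qquad0\leq\cE-\mu\leq C\|S\|^2 .
\]
Moreover $\mu(g_\tau)=\mu_0+\frac12\langle N\tau,\tau\rangle+O(|\tau|^3)$.
\end{lemma}

\begin{proof}
Let $\psi:=f_g-h$, so that $Z=S+\nabla d\psi$ and $\Delta\psi=\Tr Z$. Then $\|d\psi\|_{H^1}\leq C\|Z\|$, whence $\|S\|\leq C\|Z\|$. For any function $u$ we have the Bianchi identity
\begin{equation}\label{bianchi}
2\dv_{e^{-u}dV}(\Ric+\nabla du-g)=d\big(2\Delta u-|\nabla u|^2+\Scal+2u\big).
\end{equation}
For $u=f_g$ the function in brackets on the right is the constant $\mu+2n$. So $Z$ is orthogonal to $\nabla d\psi$ in $L^2(e^{-f_g}dV_g)$, and $\|Z\|\leq C\|S\|$. Integrating the same constant against $e^{-h}dV_g$ gives
\[
\cE-\mu=\int_X(|\nabla\psi|^2-2\psi)e^{-h}dV_g\leq\int_X|\nabla\psi|^2e^{-h}dV_g ,
\]
by Jensen's inequality. This proves the second estimate.

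The derivative of $Z$ at $g_0$ in the direction $\tau$ is $-N\tau+\nabla d\dot\psi$. It is divergence free, and so is $N\tau$. Hence $\nabla d\dot\psi=0$, and the Hessian of $\mu$ on $\cH$ is $N$.
\end{proof}

\section{The supremum of the entropy along the Kuranishi family}

For a Fano manifold $Y$ let $\Lambda(Y)$ be the supremum of $\mu$ over the K\"ahler metrics in $2\pi c_1(Y)$. Suppose that $Y$ is embedded by a large multiple of $-K_Y$, and that $M$ is a matrix diagonalizable with real eigenvalues. Suppose that $e^{tM}Y$ converges to a Fano manifold $Y_0$ as $t\to\infty$. This is a special $\R$-degeneration with smooth central fibre. On $Y_0$ the group $e^{tM}$ is the flow of $\frac12\nabla\theta$, where $\theta$ is a Killing potential of a suitable Fano structure. Put
\[
H(Y_0,\theta):=2\int_{Y_0}\theta e^{-h}dV+2\log\int_{Y_0}e^{-\theta}dV .
\]
This invariant extends to special $\R$-degenerations with singular central fibre. We need the following results, written in our normalization.
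\begin{itemize}
\item[(F1)] Along every flow on $Y$, $\mu(g(t))\to\Lambda(Y)$. Moreover $\Lambda(Y)$ is the minimum of $H$ over the special $\R$-degenerations of $Y$ (Dervan-Sz\'ekelyhidi \cite[Theorems 1.4 and 3.2]{DS}).
\item[(F2)] The minimizing degeneration is unique, and its central fibre is $W(Y)$ (Han-Li \cite[Theorem 1.2]{HL}).
\item[(F3)] The flow converges in the Gromov-Hausdorff sense to a soliton on a $\mathbb Q$-Fano variety $Y_\infty$, and in the Cheeger-Gromov sense on its regular part \cite{CW,CSW}. The limit does not depend on the initial metric (\cite[Corollary 1.4]{HL}; see also \cite{WZ}).
\end{itemize}

The next statement is the analogue of Kirwan's description of the unstable strata of a moment map \cite{Ki}.

\begin{proposition}\label{sup}
There are $\varepsilon,\delta>0$ such that the following holds for $|\tau|<\varepsilon$. If $\tau^+\neq0$, then $\Lambda(X_\tau)\geq\mu_0+\delta$. If $\tau^+=0$, then $X_\tau$ has a special $\R$-degeneration to $X_{\tau^0}$ with $H=\mu_0$, and so $\Lambda(X_\tau)\leq\mu_0$.
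\end{proposition}

\begin{proof}
Let $\tau_s:=e^{sN}\tau$. By (\ref{equiv}) and integrability,
\[
\frac d{ds}J_{\tau_s}=\tfrac12J_{\tau_s}L_\xi J_{\tau_s}=L_{V_s}J_{\tau_s},\qquad V_s:=\tfrac12J_{\tau_s}\xi=-\tfrac12\nabla_{g_{\tau_s}}f .
\]
So $X_{\tau_s}\cong X_\tau$ as long as $\tau_s$ stays in the Kuranishi ball.

Suppose $\tau^+\ne0$, and let $\lambda$ be the least positive eigenvalue of $N$. Given a small $r>\varepsilon$, choose $s>0$ with $|\tau_s^+|=r$. The other components of $\tau_s$ have not grown. Lemma \ref{compare} gives
\[
\Lambda(X_\tau)\geq\mu(g_{\tau_s})\geq\mu_0+\tfrac12\lambda r^2-C\varepsilon^2-Cr^3 .
\]
Fixing first $r$ and then $\varepsilon$, we obtain the claim with $\delta=\lambda r^2/4$.

If $\tau^+=0$, then $\tau_s\to\tau^0$ exponentially. Lemma \ref{degen} of the appendix gives a special $\R$-degeneration to $X_{\tau^0}$ with $\theta=f$. Lemma \ref{inv} of the appendix, applied to the path $(s\tau^0,0)$, gives $H(X_{\tau^0},f)=\mu_0$.
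\end{proof}

\section{The gradient inequality along K\"ahler structures}

We first solve the soliton equation modulo $\fk$ over $\cH^0$, in the spirit of \cite{Sz,In}. For $\sigma\in\cH^0$ consider the equation
\[
h(\sigma,\chi)-\theta(\sigma,\chi)-u_\eta(\sigma,\chi)-c=0 .
\]
The unknowns are $\eta\in\fk$, $c\in\R$ and a $\xi$-invariant function $\chi\perp\cN$ of class $C^{8,\alpha}$. By (\ref{ricpot}) the linearization at $0$ is $(1-\Box)\chi-u_\eta-c$. It is an isomorphism onto the $\xi$-invariant functions of class $C^{6,\alpha}$. So there is a unique small solution $(\chi_\sigma,\eta_\sigma,c_\sigma)$. It is smooth and $K$-equivariant in $\sigma$, and it is $O(|\sigma|^2)$ by Lemma \ref{lin}.

Write $p(\sigma):=(\sigma,\chi_\sigma)$ and $\eta:=\eta_\sigma$. Let $P(\sigma)$ be the quartic term in the Taylor expansion of $|\eta_\sigma|^2$.

\begin{lemma}\label{slice}
For small $\sigma\in\cH^0$ we have
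\begin{align}
S(p(\sigma))&=-\tfrac12J_0L_\eta\sigma+O(|\sigma|\,|L_\eta\sigma|)\quad\text{in }C^1,\label{Sp}\\
\cE(p(\sigma))&=\mu_0-|\eta|^2+O(|\sigma|\,|\eta|^2),\label{Ep}\\
|\eta|^3&\leq C|L_\eta\sigma|^2,\label{neeman}\\
-\tfrac12J_0L_\eta\sigma&=\nabla P(\sigma)+O(|\sigma|^4).\label{gradP}
\end{align}
\end{lemma}

\begin{proof}
The structure $p=p(\sigma)$ is $\xi$-invariant, so $\theta(p)$ is a Killing potential and $S(p)=(\nabla du_\eta(p))''$. By equivariance, $L_\eta\alpha_p$ and $L_\eta g_p$ are the derivatives of $\alpha_{p(\sigma)}$ and $g_{p(\sigma)}$ in the direction $L_\eta\sigma$. Hence $L_\eta\alpha_p$ and $L_\eta g_p-L_\eta\sigma$ are $O(|\sigma||L_\eta\sigma|)$ in $C^2$. Now (\ref{Sp}) follows from (\ref{cartan}) and (\ref{ham}).

Let $w:=h-\theta=u_\eta(p)+c_\sigma$. By Lemma \ref{inv}, $\int_X(e^w-1)e^{-h}dV=0$. So $w$ has a zero, and $c_\sigma=O(|\eta|)$. The same identity then gives $w=u_\eta+O(|\sigma||\eta|)$. Using Lemma \ref{inv} again,
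\[
\mu_0-\cE(p)=-2\int_Xwe^{-h}dV=2\int_X(e^w-1-w)e^{-h}dV .
\]
This proves (\ref{Ep}).

For (\ref{neeman}) consider, for $\zeta\in\fk$, the smooth function
\[
m_\zeta(\sigma):=\int_Xu_\zeta(p)\,(e^{-\theta}-e^{-h})\,dV=\langle\zeta,\eta\rangle+O(|\sigma||\zeta||\eta|).
\]
By Lemma \ref{inv} it vanishes on $\ker L_\zeta\subset\cH^0$. It is invariant under the flow of $\zeta$, so its differential vanishes on this subspace too. Therefore
\begin{equation}\label{quad}
|m_\zeta(\sigma)|\leq C|\zeta|\operatorname{dist}(\sigma,\ker L_\zeta)^2 .
\end{equation}
Fix the Lie algebra $\mathfrak t$ of a maximal torus of $K$. It has finitely many weights $\beta$ on $\cH^0$. So there is $\kappa>0$ such that each unit vector $e\in\mathfrak t$ lies within $1/2$ of the subspace
\[
\mathfrak t_e:=\bigcap\{\ker\beta:\ |\beta(e)|\leq\kappa\}.
\]
By equivariance we may assume $0\neq\eta\in\mathfrak t$. Let $e=\eta/|\eta|$ and let $\zeta$ be the orthogonal projection of $e$ to $\mathfrak t_e$. Then $\langle\zeta,e\rangle\geq3/4$, so $m_\zeta(\sigma)\geq|\eta|/2$. Every weight with $\beta(\zeta)\neq0$ has $|\beta(e)|>\kappa$, so $\operatorname{dist}(\sigma,\ker L_\zeta)\leq\kappa^{-1}|L_e\sigma|$. Thus (\ref{quad}) gives $|\eta|\leq C|L_e\sigma|^2$, which is (\ref{neeman}).

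Finally $S(p)=O(|\sigma|^3)$. By (\ref{Ep}) and Lemma \ref{compare}, the smooth function $\mu(g_{p(\sigma)})$ equals $\mu_0-P(\sigma)+O(|\sigma|^5)$. Its derivative in a unit direction $\sigma_1\in\cH^0$ is $-\langle S(p)+\nabla d\psi,\sigma_1\rangle+O(|\sigma|^4)$, where $\psi=f_g-h$ and $\|d\psi\|_{H^1}=O(|\sigma|^3)$. Since $\sigma_1$ is divergence free, the Hessian term contributes only $O(|\sigma|^4)$. Together with (\ref{Sp}) this gives (\ref{gradP}).
\end{proof}

\begin{proposition}\label{normal}
Let $x=(\tau,\chi)$ with $\chi\perp\cN$ and $r:=|\tau|+\|\chi\|_{C^4}$ small. Put $\sigma:=\tau^0$, $\eta:=\eta_\sigma$ and $y:=x-p(\sigma)$. Then
\begin{align}
|L_\eta\sigma|+\|y\|&\leq C\|S(x)\|,\label{coerc}\\
\big\|S(x)+\tfrac12J_0L_\eta\sigma-dS(y)\big\|&\leq Cr\|S(x)\|,\label{Sx}\\
\big|\mu(g_x)-\mu_0+|\eta|^2\big|&\leq C\big(|\sigma||\eta|^2+\|S(x)\|^2\big).\label{mux}
\end{align}
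\end{proposition}

\begin{proof}
By (\ref{ricpot}), $S(x)$ is pointwise a smooth function of $\tau$ and of the $4$-jet of $\chi$. So $\|S(x)-S(p)-dS(y)\|\leq Cr\|y\|$. By (\ref{Sp}), the left side of (\ref{Sx}) is at most $Cr(|L_\eta\sigma|+\|y\|)$. By Lemma \ref{lin}, $dS(y)$ controls $\|y\|$ and is orthogonal to $J_0L_\eta\sigma\in\cH^0\subset\ker\cL$. For small $r$ this gives (\ref{coerc}), and then (\ref{Sx}).

The first variation of $\cE=\W(g,h)$ is
\[
-\int_X\langle S,\dot g\rangle e^{-h}dV+\int_X\big(2\Delta h-|\nabla h|^2+\Scal+2h\big)\,(e^{-h}dV)^{\cdot}.
\]
The measure $(e^{-h}dV)^{\cdot}$ has mass zero. By (\ref{bianchi}), the function in brackets has oscillation $O(\|S\|_{C^1})$. Hence $|d\cE_p(y)|\leq C|L_\eta\sigma|\|y\|$. By (\ref{ricpot}), the second derivative of $\cE$ along the segment from $p$ to $x$ is $O(\|y\|^2)$. So $|\cE(x)-\cE(p)|\leq C\|S(x)\|^2$. Now (\ref{mux}) follows from (\ref{Ep}) and Lemma \ref{compare}.
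\end{proof}

We can now prove the inequality in Theorem \ref{loj}. Its optimality is shown at the end of Section \ref{sec-rate}.

\begin{proof}
By Lemma \ref{gauge} it suffices to treat the structures of Proposition \ref{normal}. By (\ref{neeman}) and (\ref{coerc}), $|\eta|^2\leq C\|S\|^{4/3}$. Then (\ref{mux}) and Lemma \ref{compare} give $|\mu-\mu_0|\leq C\|Z\|^{4/3}$.
\end{proof}

\section{The stability of the flow}

Along the K\"ahler-Ricci flow we have $\dot h=\frac12\Delta h+h+\mathrm{const}$. Hence $\nabla dh$ and its anti-linear part $S$ solve $\dot v=\frac12\Delta_Lv+v$, where $\Delta_L$ is the Lichnerowicz Laplacian. In the gauge (\ref{flow}) this reads
\begin{equation}\label{evol}
\dot S=\tfrac12\Delta_hS+\Rm(S)-S^2 .
\end{equation}
The following argument is that of \cite{SW}, with our exponent.

\begin{lemma}\label{conv}
Consider a flow with symplectic form $\omega$ which starts $C^\infty$-close enough to the soliton, and suppose that $E(t):=\mu_0-\mu(g(t))\geq0$ for all $t$. Then it stays close to the soliton and converges in $C^\infty$ to a soliton $g_\infty$ of entropy $\mu_0$. With $\ell(t):=\int_t^\infty\|S\|$ we have, for $t\geq1$ and all $k$,
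\begin{equation}\label{length}
E(t)\leq Ct^{-2},\qquad\ell(t)\leq CE(t)^{1/4},\qquad\|g(t)-g_\infty\|_{C^k}\leq C_k\,\ell(t-1).
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal U$ be a small $C^{k_0}$-ball around the soliton in which Theorem \ref{loj} and Lemma \ref{compare} hold. If $E$ vanishes at some time, the flow is stationary afterwards. While $E>0$ and the flow is in $\mathcal U$,
\[
-\dot E\geq c\|Z\|^2\geq c'E^{3/2},\qquad-\frac d{dt}E^{1/4}\geq c\|S\| .
\]
Shi's estimates and the parabolic estimates for (\ref{evol}) give $\|S(t)\|_{C^{k_0}}\leq C\int_{t-1}^t\|S\|$ for $t\geq1$. So $\|g(t)-g(1)\|_{C^{k_0}}\leq CE(0)^{1/4}$ up to the exit time from $\mathcal U$. On $[0,1]$ the flow depends continuously on its initial value. Hence it never leaves $\mathcal U$ if it starts close enough.

The parabolic estimate then holds in every $C^k$, by induction on $k$, so the flow converges in $C^\infty$. The limit has $S=0$, and its entropy is $\mu_0$ by Theorem \ref{loj}. Integrating the inequalities above gives (\ref{length}).
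\end{proof}

\begin{corollary}\label{smooth}
If $Y_\infty$ is smooth, then every flow on $Y$ converges in $C^\infty$, at rate $O(t^{-1/2})$, to a soliton of entropy $\Lambda(Y)$.
\end{corollary}

\begin{proof}
By (F3), the structures at some times $t_j\to\infty$ converge smoothly, modulo diffeomorphisms, to a soliton on $Y_\infty$. Its entropy is $\Lambda(Y)$ by (F1). By Moser's lemma we may assume that these structures have the same symplectic form as the soliton. Apply Lemma \ref{conv} at this soliton, starting from a large $t_j$.
\end{proof}

We are ready to prove the main result, Theorem \ref{main}.

\begin{proof}
Part (b) follows from Proposition \ref{sup} and (F1). Let $\tau^+=0$. Then $\Lambda(X_\tau)\leq\mu_0$ by Proposition \ref{sup}. For $\varepsilon$ small, Lemma \ref{conv} therefore applies to the flow starting at $g_\tau$. So $\Lambda(X_\tau)=\mu_0$ and $(X_\tau)_\infty$ is smooth. Corollary \ref{smooth} gives (a) for every initial metric.
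\end{proof}

In particular the degeneration of Proposition \ref{sup} is minimizing. By (F2),
\begin{equation}\label{Wtau}
W(X_\tau)\cong X_{\tau^0}\qquad\text{if }|\tau|<\varepsilon\text{ and }\tau^+=0 .
\end{equation}

\section{The exact rate of convergence}\label{sec-rate}

It remains to prove Theorem \ref{rate}.

\begin{proof}
The first assertion is Corollary \ref{smooth}. We take the limit of the flow as the reference soliton $(J_0,g_0)$. For large $t$, Lemma \ref{gauge} gives diffeomorphisms $\Phi_t\to\mathrm{id}$ and coordinates $(\tau(t),\chi(t))\to0$ with $X_{\tau(t)}\cong Y$. Since $\Lambda(Y)=\mu_0$, Proposition \ref{sup} forces $\tau^+(t)=0$. Put $\sigma=\tau^0(t)$ and $\eta=\eta_\sigma$. By (\ref{Wtau}), $X_\sigma\cong W(Y)$.

\emph{Step 1: the exponential case.} Suppose $W(Y)\cong X_0$. The Kodaira-Spencer map $\cH\to H^1(X_\sigma,T_{X_\sigma})$ is onto by completeness. The two spaces have the same dimension, so it is injective. By (\ref{equiv}), $L_\eta\sigma$ is in its kernel, so $\eta=0$ by (\ref{neeman}). Then (\ref{mux}) gives $E\leq C\|Z\|^2\leq-C\dot E$. By (\ref{length}) the convergence is exponential.

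Conversely, suppose that $\|S\|$ decays exponentially. By (\ref{length}) and Lemma \ref{degen}, $Y$ has a special $\R$-degeneration to $X_0$ with $H=\mu_0=\Lambda(Y)$. So $W(Y)\cong X_0$ by (F2).

From now on we assume $W(Y)\not\cong X_0$. Thus $a(t):=\|S(t)\|$ does not decay exponentially. In particular it never vanishes.

\emph{Step 2: the kernel of $\cL$ dominates.} We use a discrete form of the argument of Merle-Zaag \cite{MZ}. By (\ref{evol}), $\dot S=(\cL+\mathcal R_t)S$, where $\mathcal R_t$ is a linear operator of order two whose coefficients tend to $0$ in $C^\infty$. The energy estimate gives
\begin{equation}\label{semigroup}
\|S(t+s)-e^{s\cL}S(t)\|=o(a(t))\qquad\text{uniformly for }0\leq s\leq1 .
\end{equation}
Let $a_+,a_0,a_-$ be the norms of the projections of $S$ to the positive, zero and negative spectral subspaces of $\cL$. For some $q>1$, and up to errors $o(a(t))$,
\[
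a_+(t+1)\geq qa_+(t),\qquad a_0(t+1)=a_0(t),\qquad a_-(t+1)\leq q^{-1}a_-(t).
\]
If $a_+\geq a_0+a_-$ at a large time $t$, then this persists at $t+1,t+2,\dots$ and $a_+$ grows geometrically. This is impossible, so $a_+<a_0+a_-$ for all large $t$.

If $a_->a_0$ at all large integers, then $a$ decays exponentially, which we have excluded. So $a_0\geq a_-$ at arbitrarily large integers, and this inequality also persists. By (\ref{semigroup}) we get $a\leq Ca_0$ for all large real $t$. The ratios $a_\pm/a_0$ are therefore bounded, and the three relations above show that their upper limits are zero. Thus
\[
a_\pm=o(a),\qquad a(t+1)/a(t)\to1 .
\]

\emph{Step 3: the lower bound.} The tensor $S(t)$ is within $o(a)$ of the finite-dimensional space $\ker\cL$. Hence $\Phi_t^*S(t)=S(t)+o(a)$. Project (\ref{Sx}) to $\ker\cL$ and use Lemma \ref{lin}. This gives $S(t)=-\frac12J_0L_\eta\sigma+o(a)$, so that $a\leq C|\sigma|^3$. By (\ref{gradP}) and (\ref{mux}),
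\begin{equation}\label{asym}
S(t)=\nabla P(\sigma)+o(|\sigma|^3),\qquad E(t)=P(\sigma)+o(|\sigma|^4).
\end{equation}
Lemma \ref{gauge}, (\ref{length}) and Step 2 give $|\sigma|\leq C\ell(t-1)\leq C'\ell(t)$. So $-\dot\ell=a\leq C\ell^3$, and $\ell\geq ct^{-1/2}$. By (\ref{length}), $E\geq ct^{-2}$.

\emph{Step 4: the limit.} Let $\pi$ be the projection to $\cH^0$ and put $z:=\sqrt t\,\pi(g(t)-g_0)$. By (\ref{length}) and Lemma \ref{gauge}, $z$ is bounded and $\sqrt t\,\sigma=z+o(1)$. Since $\dot g=-S$, the relations (\ref{asym}) give $t^2E=P(z)+o(1)$, $\sqrt t\,(g(t)-g_0)=z+o(1)$ in $L^2$, and
\[
\frac{dz}{d\log t}=-\nabla F(z)+o(1),\qquad F(z):=P(z)-\tfrac14|z|^2 .
\]
At late times $F(z)$ can cross a given regular value only downwards. Regular values are dense, so $F(z)$ converges to a number $-\gamma$.

Any limit of translates of $z$ in the variable $\log t$ is a gradient line on which $F$ is constant. So every limit point of $z$ is a critical point of $F$. At such a point Euler's identity gives $|z|^2=8P(z)$, hence $F(z)=-P(z)$. We conclude that $P(z)\to\gamma$ and $|z|^2\to8\gamma$. Finally $\gamma>0$ by Step 3.
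\end{proof}

We deduce the optimality statement in Theorem \ref{loj}.

\begin{proof}
The Mukai-Umemura threefold is K\"ahler-Einstein \cite{Do}, so $\cH=\cH^0$. It has arbitrarily small deformations $X_\tau$ without K\"ahler-Einstein metrics \cite{Ti}. The flow from $g_\tau$ stays near $g_0$, and its limit is K\"ahler-Einstein \cite{SW}. This limit is not isomorphic to $W(X_\tau)\cong X_\tau$, so $E\sim\gamma t^{-2}$. An exponent smaller than $3/4$ would give $E=o(t^{-2})$.
\end{proof}

\section{Appendix}

\subsection{Integrals of Hamiltonians}

The following invariance properties are classical. We include the proof because the complex structure varies.

\begin{lemma}\label{inv}
Let $\zeta\in\fk$, and let $x_s$ be a smooth path of small pairs with $x_0=0$, each invariant under $\xi$ and $\zeta$. Then at every $x_s$
\[
\int_Xe^{-\theta}dV=1,\quad2\int_X\theta e^{-h}dV=\mu_0,\quad\int_Xu_\zeta e^{-\theta}dV=\int_Xu_\zeta e^{-h}dV=0 .
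\]
\end{lemma}

\begin{proof}
The identities hold at $s=0$. Define $V_s$ by $\omega_{x_s}(V_s,\cdot)=-\dot\alpha_{x_s}$. By (\ref{cartan}), its flow pulls $\omega_{x_s}$, $\theta(x_s)$ and $u_\zeta(x_s)$ back to $\omega$, $f$ and $u_\zeta$. So the two integrals against $e^{-\theta}dV$ are constant.

The function $u=u_\zeta(x_s)$ is a Killing potential. Hence $u+\frac12\Delta_hu$ is constant on $X$ \cite{Fu}, and it equals $\int_Xue^{-h}dV$. Evaluate it at a zero $o$ of $\zeta$. The value $u(o)$ does not depend on $s$. The number $\frac12\Delta_hu(o)$ is the sum of the weights of $\zeta$ on the complex tangent space at $o$. It is continuous in $s$ and takes finitely many values, so it is constant. The same argument applies to $\theta$.
\end{proof}

\subsection{Exponentially convergent families}

The idea of the next proof comes from \cite{CSW}.

\begin{lemma}\label{degen}
Let $(J(t),\omega)$ be Fano structures with $\dot J=L_{V_t}J$. Suppose that $J(t)\to J_\infty$ and $V_t\to-\frac12\nabla_{g_\infty}\theta$ exponentially in every $C^k$. Then $(X,J(0))$ has a special $\R$-degeneration to $(X,J_\infty)$, on which the one-parameter group is the flow of $\frac12\nabla\theta$.
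\end{lemma}

\begin{proof}
The limit of $\dot J$ must vanish, so $\theta$ is a Killing potential and $\dot J$ decays exponentially. Let $\phi_t$ be the inverse of the flow of $-V_t$, so that $J(t)=\phi_t^*J(0)$.

Fix a large $m$ and regard sections of $-mK$ as complex tensor fields on $X$. By Kodaira vanishing, the spaces of holomorphic sections depend smoothly on the complex structure. So they have bases $s_t$ such that $s_t-s_\infty$ and $\dot s_t$ decay exponentially. Write $s_t=U_t\,\phi_t^*s_0$ with invertible matrices $U_t$. Then
\[
\dot U_tU_t^{-1}s_t=\dot s_t-L_{V_t}s_t .
\]
Hence $\dot U_tU_t^{-1}$ converges exponentially to the matrix $M$ defined by $Ms_\infty=\frac12L_{\nabla\theta}s_\infty$. Since $J_\infty\nabla\theta$ is Killing, $M$ is diagonalizable with real eigenvalues.

By Levinson's theorem \cite[Theorem 1.3.1]{Ea}, an integrable perturbation of the system $\dot U=MU$ has a fundamental matrix $(I+o(1))e^{tM}$. So $U_t=(I+o(1))e^{tM}U$ for a fixed invertible $U$. Let $Y$ be the projective image of $X$ under $s_0$. The images $U_tY$ under $s_t$ converge smoothly to the image of $(X,J_\infty)$. Therefore $e^{tM}(UY)$ has the same limit.
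\end{proof}

\begin{thebibliography}{99}

\bibitem{CHI} H.-D. Cao, R. Hamilton, T. Ilmanen, \emph{Gaussian densities and stability for some Ricci solitons}, arXiv:math/0404165.

\bibitem{CZ} H.-D. Cao, M. Zhu, \emph{On second variation of Perelman's Ricci shrinker entropy}, Math. Ann. 353 (2012).

\bibitem{CZ2} H.-D. Cao, M. Zhu, \emph{Linear stability of compact shrinking Ricci solitons}, arXiv:2304.01453.

\bibitem{CSW} X. Chen, S. Sun, B. Wang, \emph{K\"ahler-Ricci flow, K\"ahler-Einstein metric, and K-stability}, Geom. Topol. 22 (2018).

\bibitem{CW} X. Chen, B. Wang, \emph{Space of Ricci flows (II)}, arXiv:1405.6797.

\bibitem{DS} R. Dervan, G. Sz\'ekelyhidi, \emph{The K\"ahler-Ricci flow and optimal degenerations}, J. Differential Geom. 116 (2020), arXiv:1612.07299.

\bibitem{Do} S. Donaldson, \emph{A note on the $\alpha$-invariant of the Mukai-Umemura 3-fold}, arXiv:0711.4357.

\bibitem{Ea} M. S. P. Eastham, \emph{The asymptotic solution of linear differential systems}, Oxford University Press, 1989.

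\bibitem{Fu} A. Futaki, \emph{K\"ahler-Einstein metrics and integral invariants}, Lecture Notes in Math. 1314, Springer, 1988.

\bibitem{HM} S. Hall, T. Murphy, \emph{Variation of complex structures and the stability of K\"ahler-Ricci solitons}, arXiv:1206.4922.

\bibitem{HL} J. Han, C. Li, \emph{Algebraic uniqueness of K\"ahler-Ricci flow limits and optimal degenerations of Fano varieties}, Geom. Topol. 28 (2024), arXiv:2009.01010.

\bibitem{In} E. Inoue, \emph{The moduli space of Fano manifolds with K\"ahler-Ricci solitons}, Adv. Math. 357 (2019).

\bibitem{Ki} F. Kirwan, \emph{Cohomology of quotients in symplectic and algebraic geometry}, Princeton University Press, 1984.

\bibitem{Ku} M. Kuranishi, \emph{New proof for the existence of locally complete families of complex structures}, Proc. Conf. Complex Analysis (Minneapolis, 1964), Springer, 1965.

\bibitem{La} S. T. Lam, \emph{Complete asymptotics of the K\"ahler-Ricci flow on K-semistable Fano manifolds}, arXiv:2612.13494.

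\bibitem{LT} L. Lavoyer, A. Thompson, \emph{Linear stability of steady and expanding K\"ahler-Ricci solitons}, arXiv:2609.21472.

\bibitem{MZ} F. Merle, H. Zaag, \emph{Optimal estimates for blowup rate and behavior for nonlinear heat equations}, Comm. Pure Appl. Math. 51 (1998).

\bibitem{NO} K. Naff, T. Ozuch, \emph{Linear stability and instability of K\"ahler Ricci solitons}, arXiv:2511.15885.

\bibitem{Ne} A. Neeman, \emph{The topology of quotient varieties}, Ann. of Math. 122 (1985).

\bibitem{Pa1} N. Pali, \emph{The total second variation of Perelman's $\W$-functional}, arXiv:1201.0969.

\bibitem{Pa2} N. Pali, \emph{The Soliton-Ricci flow with variable volume forms}, arXiv:1406.0806.

\bibitem{PP} B. Pasquier, N. Perrin, \emph{Local rigidity of quasi-regular varieties}, Math. Z. 265 (2010).

\bibitem{Per} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

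\bibitem{SW} S. Sun, Y. Wang, \emph{On the K\"ahler-Ricci flow near a K\"ahler-Einstein metric}, J. Reine Angew. Math. 699 (2015).

\bibitem{Sz} G. Sz\'ekelyhidi, \emph{The K\"ahler-Ricci flow and K-polystability}, Amer. J. Math. 132 (2010).

\bibitem{Ti} G. Tian, \emph{K\"ahler-Einstein metrics with positive scalar curvature}, Invent. Math. 130 (1997).

\bibitem{TZZ} G. Tian, L. Zhang, X. Zhu, \emph{K\"ahler-Ricci flow for deformed complex structures}, arXiv:2107.12680.

\bibitem{TZ} G. Tian, X. Zhu, \emph{Perelman's W-functional and stability of K\"ahler-Ricci flow}, arXiv:0801.3504.

\bibitem{WZ} F. Wang, X. Zhu, \emph{Uniformly strong convergence of K\"ahler-Ricci flows on a Fano manifold}, arXiv:2009.10354.

\end{thebibliography}

\end{document}
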